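\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Rl}{\mathbb R}
\newcommand{\Hil}{\mathcal H}
\newcommand{\K}{\mathcal K}
\newcommand{\F}{\mathcal F}
\newcommand{\Ff}{\mathcal F_{\rm fin}}
\newcommand{\M}{\mathcal M}
\newcommand{\Om}{\Omega}
\newcommand{\om}{\omega}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\ot}{\otimes}
\newcommand{\bp}{\boldsymbol p}
\newcommand{\bq}{\boldsymbol q}
\newcommand{\bx}{\boldsymbol x}
\newcommand{\by}{\boldsymbol y}
\newcommand{\ba}{\boldsymbol a}
\newcommand{\bP}{\boldsymbol P}
\newcommand{\Tt}{\widetilde T}
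\newcommand{\jp}[1]{\langle #1\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Ran}{Ran}

\title{Lorentz invariant scattering and asymptotic completeness\\ in a four-dimensional planar quantum field theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The planar $\phi^3$ theory is constructed on four-dimensional Minkowski space at small coupling, without cutoffs and with a positive metric. It consists of two Poincar\'e covariant scalar fields which commute with each other at spacelike distances and describe a massive particle with infinite statistics. The S-matrix is Lorentz invariant and has non-zero amplitudes for momentum transfer and particle production. For any given $E$ and all sufficiently small couplings, the theory is asymptotically complete, and its S-matrix is unitary, at all invariant masses below $E$. The model also yields a wedge-local net whose scattering amplitudes, for all wedges, are restrictions of this single S-matrix.
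\end{abstract}

\section{Introduction}

Deformation methods have produced many interacting quantum field theories in four dimensions, at the price of a weaker form of locality. A free theory is modified in such a way that covariance and positivity of the energy survive, while commutativity is retained only between complementary wedges \cite{GL,BS,BLS}. Lechner \cite{Le12} obtained an infinite family of such models by deforming the product of the Borchers--Uhlmann algebra, and showed that in two dimensions they include integrable theories constructed in \cite{Le08}. Multi-particle scattering theory for wedge-local nets was developed later by Duell \cite{Du}, and Duell and Dybalski \cite{DD} proved asymptotic completeness for the models of \cite{GL}.

The scattering in these models is of a very special kind. The two-particle S-matrix multiplies by a phase $R(-p_1\cdot Qp_2)^2$, where the matrix $Q$ is tied to a wedge. In four dimensions it is therefore not Lorentz invariant. It also transfers no momentum and creates no particles, and the conclusions of \cite{Le12} name these two effects as the next goal. There is a structural obstacle: the deformed fields are temperate polarization-free generators, and in a local theory such operators exclude particle production \cite{BBS}. A change of particle number has been realized for massless waves in two dimensions \cite{BT}. What one would like to have is a causal four-dimensional model whose S-matrix is at once Lorentz invariant, inelastic (as it has to be in a local interacting theory \cite{Aks}), and unitary. Unitarity in the inelastic region is delicate even in two dimensions, where the classical results for weakly coupled local theories cover two and three particles \cite{SZ,CD}.

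In this paper we obtain such a model by deforming the state on the tensor algebra instead of its product. The undeformed theory is the free field on the full Fock space \cite{Gr,CL}, formally the case of \cite{Le12} in which the exchange factor is replaced by zero. We deform it by summing the planar diagrams of a cubic interaction with coupling $g$. Planar series describe matrix fields of infinite size \cite{tH74}, and their good Euclidean convergence properties are well known \cite{KNN,tH82,Ri}. Their realization by a master field has been discussed formally or order by order \cite{Ha,GG,AV,HS}, and an ordered S-matrix with its own unitarity relation was postulated in hadron physics \cite{CR}. For the related models on Moyal space, positivity has been proved for the two-point function \cite{GSW}. We are not aware of a published construction of the particles and the scattering theory of a planar model.

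For small real $g$, we prove the following.
\begin{enumerate}
\item The planar series defines two bounded, covariant, pointlike fields $\phi,\phi'$ in a positive energy representation, and $[\phi(x),\phi'(y)]=0$ for spacelike $x-y$ (Theorem \ref{thm:fields}).
\item There is an isolated mass shell. The wave operators are isometric on the full Fock space and intertwine the whole Poincar\'e group (Theorem \ref{thm:wave}).
\item For every $E$ and $|g|\le g(E)$, every state of mass less than $E$ is both an incoming and an outgoing scattering state (Theorem \ref{thm:AC}).
\item For $g\neq0$, the $2\to2$ amplitude with momentum transfer and the $2\to3$ amplitude are not zero (Theorem \ref{thm:ampl}).
\end{enumerate}
Two limitations should be kept in mind. The field $\phi$ does not commute with itself at spacelike distances, and we do not construct compactly localized observables. Moreover, completeness is proved up to an arbitrarily high mass, but not at all masses for one fixed coupling.

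Section \ref{sec:diagrams} contains the bounds on diagrams. In Section \ref{sec:RP} we develop a calculus of cluster operators and prove reflection positivity. The fields are constructed in Section \ref{sec:fields}, and the scattering states in Section \ref{sec:particles}. Asymptotic completeness is proved in Section \ref{sec:AC}, and the amplitudes are computed in Section \ref{sec:amplitudes}. Section \ref{sec:net} makes the connection with wedge-local nets, and Section \ref{sec:concl} discusses what remains open.

\section{Planar diagrams}\label{sec:diagrams}

We begin in Euclidean $\Rl^4$, with bare mass $1$. Put $\jp p=(1+p^2)^{1/2}$, $D(p)=\jp p^{-2}$ and $\om(\bp)=\jp\bp$. The letters $C,c$ denote positive constants which may change from line to line.

\begin{definition}\label{def:diagram}
A diagram $\gamma$ with $n$ legs is a finite graph embedded in a disc, considered up to orientation preserving homeomorphisms. It has $n$ univalent end points on the boundary, numbered in cyclic order, and $v(\gamma)$ trivalent vertices in the interior. Every non-empty set of interior vertices is joined to the rest of the graph by at least two edges. The legs are the edges at the end points.
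\end{definition}

The condition on sets of vertices removes vacuum parts and tadpoles. A connected diagram has $2\le n\le v+2$, and it is a rooted planar map with $(3v+n)/2$ edges. There are at most $2\cdot12^e$ rooted planar maps with $e$ edges \cite{Tu}, hence at most $C^{v+1}$ connected diagrams with $v$ vertices.

Two vertices joined by two edges form a \emph{bubble}. By Definition \ref{def:diagram}, distinct bubbles are disjoint, and a bubble encloses no other part of the diagram. To a connected $\gamma$ we assign the usual Feynman integral $\kappa_\gamma$, with a factor $D$ for each edge, legs included. The loop integral of each bubble is replaced by its value subtracted at zero momentum,
\begin{equation}\label{eq:bubble}
\Pi(p)=-\frac12\int\frac{d^4q}{(2\pi)^4}\big(D(q)-D(p-q)\big)^2=-\frac1{16\pi^2}\int_0^1\log\big(1+x(1-x)p^2\big)\,dx .
\end{equation}

We shall need test functions at sharp times. Let $\K=L^2(\Rl^3)$. A \emph{letter} $(\tau,h)\in\Rl\times\K$ stands for $\delta(x_0-\tau)\,((2\om)^{1/2}h)(\bx)$. A \emph{word} is a tensor product $F=(\tau_1,h_1)\cdots(\tau_n,h_n)$ of letters, and we put $F^\dagger=(-\tau_n,\bar h_n)\cdots(-\tau_1,\bar h_1)$. For fixed times, a word of length $n$ is a vector in $\K^{\ot n}$.

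Let $X:\K^{\ot l}\to\K^{\ot k}$, $k,l\ge1$, be bounded and commute with translations. Choose two of the $k+l$ position variables $\bx_\alpha,\bx_\beta$ of its kernel, and let $X(\ba)$ be obtained by multiplying the kernel by $e^{i\ba\cdot(\bx_\alpha-\bx_\beta)}$. This amounts to multiplying $X$ by unitaries. We measure spatial decay by
\[
\|X\|_*=\max_{\alpha,\beta}\ \max_{|\nu|\le4}\ \|\partial_{\ba}^\nu X(\ba)\| .
\]

\begin{lemma}\label{lem:power}
Let $\gamma$ be connected with $k+l$ legs, $k,l\ge1$. For words $F',F$ of lengths $k,l$ with fixed times, we have $\kappa_\gamma(F'^\dagger F)=\langle F',K_\gamma F\rangle$, where $\|K_\gamma\|_*\le C^{v(\gamma)+1}$ uniformly in the times. The same bound holds for the operator norm if the momentum space integrand is replaced by its absolute value.
\end{lemma}

\begin{proof}
Replace each maximal chain of $r\ge1$ bubbles by one \emph{dressed} edge with propagator $D(\Pi D)^r$. This function and its first four derivatives are bounded by $C^r\jp p^{-3}$. Of two parallel edges in the reduced diagram, at least one is dressed. If no vertex is left, $K_\gamma$ is a multiplication operator in momentum space and the claim is clear.

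Otherwise the integrand, including the factors $(2\om)^{1/2}$, is bounded by $C^v\prod_e\jp{p_e}^{-a_e}$. Here $a_e=2$, increased by $1$ if $e$ is dressed and lowered by $\frac12$ if $e$ is a leg. The times enter only through phases. The operator $K_\gamma(\ba)$ arises by adding $\ba$ to the spatial momenta along a path between two legs. Since at most four derivatives are distributed over $O(v)$ factors, the same bound applies to $\partial^\nu_{\ba}K_\gamma(\ba)$.

We use a multiscale decomposition, as in \cite{FMRS}. Restrict to $2^{i_e}\le\jp{p_e}<2^{i_e+1}$ and put $A_i=\{e:i_e\ge i\}$. On any graph, the real flows with prescribed sources and $|p_e|\le2^{i_e+1}$ have volume at most $4^{\#\text{edges}}\prod_{i\ge1}2^{c(A_i)}$, where $c(A)$ is the number of independent cycles in $A$. To see this, choose a spanning forest greedily in the order of decreasing $i_e$. The flows on the remaining edges are coordinates, and exactly $c(A_i)$ of these edges lie in $A_i$.

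Let $c_0$ count cycles after all end points have been identified. Let $c_1$ and $c_2$ do the same after deleting, in addition, the legs of $F$ or of $F'$, respectively. In the Schur test one fixes the spatial momenta of one group of legs and integrates over all other spatial momenta and over all energies. The restricted operator therefore has norm at most $C^v\prod_{i\ge1}2^{\delta(A_i)}$, where
\[
\delta(A)=c_0(A)+\tfrac32\big(c_1(A)+c_2(A)\big)-\sum_{e\in A}a_e .
\]
This quantity is additive over the parts of $A$ which are connected through interior vertices. Consider one such part, with $w$ vertices, $b$ inner edges and $n$ legs. Let $u$ be the number of half-edges at these vertices which do not belong to it. Then $3w=2b+n+u$, and the part has $b-w+1$ loops.

If $n=0$, then $u\ge2$ and $\delta\le4(b-w+1)-2b=4-w-u$. The number $w+u$ is even. Either $w+u\ge6$, or $w=u=2$; in the second case one edge is dressed and $\delta\le-1$. If $n\ge1$, let $j\in\{1,2\}$ be the number of groups of legs that the part meets. Then
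\[
\delta\le4(b-w+1)+(n-1)+\tfrac32(n-j)-2b-\tfrac32n=3-\tfrac32j-w-u .
\]
For $u=0$ the part is the whole diagram, so that $j=2$. For $u\ge1$ we have $w+u\ge2$. In all cases $\delta\le-w/4$, and hence $\delta(A)\le-|A|/12$. The norm is thus at most $C^v\prod_e2^{-i_e/12}$, and the sum over all $i_e$ gives the claim.
\end{proof}

For complex $|g|\le g_0$, with $g_0$ small, we can now define
\begin{equation}\label{eq:sigma}
\kappa=\sum_{\gamma\ \rm connected}g^{v(\gamma)}\kappa_\gamma,\qquad
\sigma(F)=\sum_{\pi}\ \prod_{b\in\pi}\kappa(F_b).
\end{equation}
Here $\pi$ runs over the non-crossing partitions of the letters of $F$, and $F_b$ is the subword belonging to the block $b$. Thus $\sigma$ is the sum of all diagrams, and $\kappa$ is its free cumulant. The functional $\sigma$ is holomorphic in $g$ and continuous in the times, and
\begin{equation}\label{eq:sigmabound}
|\sigma(F)|\le C^n\|h_1\|\cdots\|h_n\| .
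\end{equation}
As a functional on the tensor algebra over $\mathscr S(\Rl^4)$ it is Euclidean invariant. It is also invariant under cyclic permutation and under reversal of the letters, and it is real for real $g$. We shall decrease $g_0$ finitely many times. Unless stated otherwise, $g$ is real.

\section{Cluster operators and reflection positivity}\label{sec:RP}

Let $\F=\bigoplus_{n\ge0}\K^{\ot n}$, with vacuum $\Om$, and let $\Ff$ be the algebraic direct sum. We write $\F_\theta$ for the space with norm $(\sum_n\theta^{2n}\|\xi_n\|^2)^{1/2}$.

\begin{definition}
A cluster series $X$ is a family of power series $X_{kl}=\sum_{j\ge k+l-2}g^jX^{(j)}_{kl}$, $k,l\ge1$, whose coefficients are translation invariant operators $\K^{\ot l}\to\K^{\ot k}$ with $\|X^{(j)}_{kl}\|_*\le C^{j+1}$. The associated cluster operator is
\[
\Gamma(X)=\sum_{r\ge0}\ \sum_{k_i,l_i}X_{k_1l_1}\ot\cdots\ot X_{k_rl_r},
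\]
where the term $r=0$ is the projection onto $\Om$.
\end{definition}

The only coefficient of order zero is $X^{(0)}:=X^{(0)}_{11}$. As a map $\F_{\theta'}\to\F_\theta$,
\begin{equation}\label{eq:weighted}
\|\Gamma(X)\|\le\sum_{r\ge0}\Big(\sum_{k,l}\theta^k\theta'^{-l}\|X_{kl}\|\Big)^r .
\end{equation}
If $\theta'>\theta\|X^{(0)}\|$, then $\Gamma(X)$ is therefore bounded and holomorphic for small $|g|$. Consequently, identities between products of cluster operators which hold as formal power series also hold as operator identities between suitable spaces $\F_\theta$.

\begin{lemma}\label{lem:cluster}
\begin{enumerate}
\item[i)] A product of two cluster operators is a cluster operator.
\item[ii)] If $X^{(0)}=1$, the formal inverse of $\Gamma(X)$ is a cluster operator.
\end{enumerate}
\end{lemma}

\begin{proof}
Draw each coefficient as a \emph{box} with $l$ ordered inputs and $k$ ordered outputs. A \emph{circuit} is the wiring pattern of a composition of operators $1\ot\text{box}\ot1$. Every box has an input and an output, so by planarity every circuit is a tensor product of connected circuits in a unique way.

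In case i), the product is the sum of all circuits with two full layers of boxes. It equals $\Gamma$ of the sum of the connected ones.

In case ii), use the coefficients of $X-1$ as boxes. Then $\Gamma(X)$ is the sum of all circuits with at most one layer. Its inverse is the sum of \emph{all} circuits, each counted once and with the sign $(-1)^{\#\text{boxes}}$; this is the inversion formula of Cartier and Foata \cite{CF}. Indeed, in the product of the two sums, a circuit containing a box occurs once for each subset of its final boxes, and the signs cancel. Again the sum is $\Gamma$ of its connected part.

It remains to bound the connected circuits of total order $j\ge1$. Such a circuit has $O(j)$ boxes and wires. It is a labelled rooted planar map, so there are at most $C^j$ of them. Connectedness gives $k+l-2\le\sum_i(k_i+l_i-2)\le j$. Finally, choose a path joining two outer wires $\alpha,\beta$. Along it, $e^{i\ba\cdot(\bx_\alpha-\bx_\beta)}$ factorizes into one such factor for each box. By Leibniz' rule, the $*$-norm of the circuit is at most $Cj^4$ times the product of the $*$-norms of its boxes.
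\end{proof}

On the span of the words with times $\tau_j\ge0$, consider the Hermitian form $B(F',F)=\sigma(F'^\dagger F)$. In \eqref{eq:sigma}, the blocks which meet both words are nested, and the other blocks fill the gaps between their letters. Define
\[
wF=\sum_{U\subset\{1,\dots,n\}}F_U\prod_{J}\sigma(F_J),
\]
where $J$ runs over the maximal intervals in the complement of $U$. This map is unitriangular and hence invertible; its inverse is the free Wick ordering of \cite{An}. We obtain
\begin{equation}\label{eq:Bcirc}
B(F',F)=B^\circ(wF',wF),\qquad B^\circ(F',F)=\langle F',\Gamma(K)F\rangle .
\end{equation}
Here $K=\sum_\gamma g^{v(\gamma)}K_\gamma$, and each box carries the times of its letters. By Lemma \ref{lem:power}, $K$ is a cluster series, uniformly in the times.

Let $G=\Gamma(K)$ with all times equal to zero. Then $K^{(0)}=1$.

\begin{lemma}\label{lem:Gpos}
$G\ge0$ on $\Ff$.
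\end{lemma}

\begin{proof}
Let $K'=K-1$. For small $g$ we have $\sum_{k,l}2^{(k+l-2)/2}\|K'_{kl}\|\le\frac12$. For $\xi\in\Ff$ put $a_k=\langle\xi,(1^{\ot k}\ot G)\xi\rangle$, where $1^{\ot k}\ot G$ vanishes on lengths less than $k$. We show $a_0\ge a_1/2\ge0$ by induction on the maximal length occurring in $\xi$. This is trivial for length zero.

Expanding the first $k$ tensor factors in an orthonormal basis, the induction hypothesis gives $0\le a_{k+1}\le2a_k$ for $k\ge1$. It also shows that $G$ is positive on all shorter words, so that $|\langle\xi,(K'_{kl}\ot G)\xi\rangle|\le\|K'_{kl}\|(a_ka_l)^{1/2}$. Since $G=|\Om\rangle\langle\Om|+\sum_{k,l}K_{kl}\ot G$, we find
\[
a_0\ \ge\ a_1-\sum_{k,l}\|K'_{kl}\|\,2^{(k+l-2)/2}a_1\ \ge\ a_1/2 .\qedhere
\]
\end{proof}

This induction is modelled on \cite{BoSp}. For a single variable, the stability of positivity under small changes of free cumulants goes back to \cite{BV}.

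The next step is a Markov property. For a word $F$ with non-negative times, define $b(F)$ by $\langle\eta,b(F)\rangle=B^\circ(\eta,F)$, where $\eta\in\Ff$ is placed at time zero.

\begin{lemma}\label{lem:Markov}
For words with non-negative times, $B^\circ(F',F)=\langle b(F'),G^{-1}b(F)\rangle$ as formal power series in $g$.
\end{lemma}

\begin{proof}
We first restrict the spatial momenta of all edges to a ball, with indicator function $\chi$. In \eqref{eq:bubble} we insert the factor $\chi(\bq)\chi(\bp-\bq)$. The result is the unsubtracted bubble minus a bounded function of $\bp$ alone. We regard the latter as a bivalent vertex of order $g^2$, which is local in time. All integrals now converge without subtraction, and an edge stands for $\chi\,e^{-\om|\tau-\tau'|}/2\om$.

We admit generalized words, that is, integrals against finite measures on the times $[0,\infty)^n$ of bounded Borel functions of the times and of the momenta in the ball. Call a formal series $F$ of such words null if $\sigma(F'^\dagger F)=0$ for all $F'$. We claim that every $F$ is equal, modulo null series, to a series whose coefficients are time-zero elements of $\Ff$.

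Choose a letter of $F$ which has not yet been placed at time zero. Subtract from $F$ the word in which its $\delta_\tau$ is replaced by $e^{-\om\tau}\delta_0$. In the difference, the edge starting at this letter and ending at time $s$ stands for
\[
\chi\,\big(e^{-\om|s-\tau|}-e^{-\om(|s|+\tau)}\big)/2\om .
\]
This vanishes for $s\le0$ and is bounded by $e^{-|s-\tau|}$. There are three possibilities for the end of the edge.
\begin{itemize}
\item It is another letter, which must belong to $F$. The edge then cuts off a subword of $F$. This subword is evaluated in $\sigma$, and a shorter word remains.
\item It is a bivalent vertex. This gives $g^2$ times a word in which the letter has moved to a time $s>0$.
\item It is a trivalent vertex. This gives $g$ times a word in which the letter is replaced by two letters at a time $s>0$. To respect the tadpole condition, one subtracts the term in which these two letters are evaluated in $\sigma$ by themselves.
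\end{itemize}
None of the resulting words depends on $F'$. Modulo null series, $F$ is thus a sum of words with fewer letters away from time zero, plus $g$ times a series of generalized words. Induction on the number of these letters, and then on the order in $g$, proves the claim.

Conjugating with $w$, we find a time-zero series $\xi$ with $B^\circ(F',F)=B^\circ(F',\xi)$ for all $F'$. Taking $F'$ at time zero gives $G\xi=b(F)$. This is the asserted identity in the presence of the cutoff.

As the ball grows, the integrands converge pointwise and are dominated by the absolute values of those without cutoff. By the last statement of Lemma \ref{lem:power}, all $K_\gamma$ and $K_\gamma^*$ converge strongly. Each order of the identity is a finite sum of products of such operators, so it persists in the limit. It extends to all letters by continuity.
\end{proof}

\begin{proposition}\label{prop:RP}
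For $|g|\le g_0$, the form $B$ is positive semidefinite. The time-zero words span a dense subspace of the associated Hilbert space $\Hil$.
\end{proposition}

\begin{proof}
For $g_0$ small, independently of $F$, we have $b(F)\in\F_4$. By Lemma \ref{lem:cluster} and \eqref{eq:weighted}, the maps $G^{-1}:\F_4\to\F_2$ and $G:\F_2\to\F$ are bounded. All these objects are holomorphic in $g$, so the identity of Lemma \ref{lem:Markov} holds for $|g|\le g_0$.

Let $F$ be a linear combination of words, and put $\xi=G^{-1}b(F)\in\F_2$. Then $B^\circ(F,F)=\langle\xi,G\xi\rangle$, which is non-negative by Lemma \ref{lem:Gpos} and continuity. For $\eta\in\Ff$ we have $B^\circ(F-\eta,F-\eta)=\langle\xi-\eta,G(\xi-\eta)\rangle$, which can be made arbitrarily small. Now use \eqref{eq:Bcirc}.
\end{proof}

The class of the empty word is again denoted $\Om$. Mapping a time-zero word $\xi$ to the class of $w^{-1}\xi$ defines a bounded operator with dense range,
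\[
\iota:\F_{3/2}\to\Hil,\qquad\langle\iota\eta,\iota\xi\rangle=\langle\eta,G\xi\rangle .
\]

\section{The fields on Minkowski space}\label{sec:fields}

From now on, $W_0=\{x:x^1>|x^0|\}$ denotes the right wedge in Minkowski space, and $\tilde f(p)=\int f(x)e^{ip\cdot x}d^4x$.

\begin{theorem}\label{thm:fields}
Let $|g|\le g_0$. On $\Hil$ there are a continuous unitary representation $U$ of the proper orthochronous Poincar\'e group, with positive energy and invariant vector $\Om$, and two Hermitian, covariant, tempered scalar fields $\phi,\phi'$ with the following properties.
\begin{enumerate}
\item[i)] The smeared fields are bounded, uniformly in $g$. The Schwinger functions of $\phi$ are given by $\sigma$ at ordered times.
\item[ii)] $[\phi(f),\phi'(f')]=0$ if the supports of $f$ and $f'$ are spacelike separated.
\item[iii)] $\phi(f)\Om=\phi'(f)\Om$. There is a unitary involution $\Theta$ which commutes with $U$, fixes $\Om$, and exchanges $\phi$ and $\phi'$.
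\item[iv)] For each wedge $W$, the vector $\Om$ is cyclic and separating for the von Neumann algebra generated by the $\phi(f)$ with $\supp f\subset W$.
\end{enumerate}
\end{theorem}

\begin{proof}
We follow the reconstruction of \cite{OS}. If $L$ is symmetric for $B$ and $B(F,L^{2N}F)\le C_FC^{2N}$ for all $F$ and $N$, then iterating the Schwarz inequality gives $\|L\|\le C$. By \eqref{eq:sigmabound}, this applies with $C=1$ to the positive time translations. They form a continuous semigroup $e^{-\tau H}$ with $H\ge0$.

The same argument applies to left multiplication $\phi_0(h)$ by a real letter $(0,h)$. It also applies to right multiplication $\phi_0'(h)$, which is symmetric because $\sigma$ is cyclic. Hence $\|\phi_0(h)\|,\|\phi'_0(h)\|\le C\|h\|$. Left and right multiplications commute, and they agree on $\Om$. By Proposition \ref{prop:RP}, $\Om$ is cyclic for each of the two families. Reversal of words defines $\Theta$. Put
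\[
\phi(t,h)=e^{itH}\phi_0(h)e^{-itH},\qquad\phi(f)=\int\phi\big(t,(2\om)^{-1/2}f(t,\cdot)\big)\,dt,
\]
and define $\phi'$ in the same way.

Let $\phi_0^\#$ stand for either field. For $\tau_1<\dots<\tau_n$, the function
\begin{equation}\label{eq:schwinger}
\langle\Om,\phi_0^\#(h_1)e^{-(\tau_2-\tau_1)H}\phi_0^\#(h_2)\cdots\phi_0^\#(h_n)\Om\rangle
\end{equation}
is the value of $\sigma$ on the word consisting of the unprimed letters in increasing order, followed by the primed letters in decreasing order. It extends to a bounded holomorphic function of the time differences in the right half plane. The corresponding unsmeared function is annihilated by $\sum_j(\tau_j\partial/\partial x_j^1-x_j^1\partial/\partial\tau_j)$ at real times, hence everywhere. Its boundary value, a mixed Wightman function of $\phi$ and $\phi'$, is therefore invariant under boosts. Invariance under translations and rotations is evident. This defines $U$, and the spectrum condition follows from $H\ge0$. We have proved i) and iii).

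For ii), let $c(x,y)$ be a matrix element of $[\phi(x),\phi'(y)]$, and let $c_\eps$ be its convolution with an approximate identity. By covariance, both fields have bounded restrictions to every spacelike hyperplane $\Sigma$, and these restrictions commute. The integral of $c_\eps$ against a test function on $\Sigma\times\Sigma$ thus tends to zero, with a bound that is locally uniform in $\Sigma$ and in the test function.

The set $\{x-y\in W_0\}$ is smoothly fibred by open subsets of the spaces $\Sigma\times\Sigma$, where $\Sigma$ runs through the images of the hyperplanes $\{x^0=s\}$ under boosts in the $x^1$-direction. By Fubini's theorem and dominated convergence, $c$ vanishes on this set. Rotations give all other spacelike pairs.

Finally, the Reeh--Schlieder argument shows that $\Om$ is cyclic for $\phi$ in $W$ and for $\phi'$ in $W'$. Together with ii) this gives iv).
\end{proof}

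\section{Particles and scattering states}\label{sec:particles}

We study the spectrum through the transfer operator. Fix $E\ge1$. In this section and the next, $g$ is assumed to be small depending on $E$, and constants may depend on $E$. For statements which do not involve $E$, it suffices to take $E=1$.

Let $K^{[1]}$ be the series $K$ with the letters of $F'$ at time $0$ and those of $F$ at time $1$. By Lemma \ref{lem:cluster},
\[
T:=G^{-1}\Gamma(K^{[1]})=\Gamma(t),\qquad t^{(0)}=e^{-\om},
\]
is a cluster operator. Since $2\|t^{(0)}\|<1$, it is bounded from $\F$ to $\F_2$. By \eqref{eq:Bcirc}, $e^{-H}\iota=\iota T$.

The boxes $t_{k1}$ and $t_{1k}$ describe the virtual cloud of a single particle. We remove them at bounded momenta.

\begin{lemma}\label{lem:dress}
There is a cluster series $s$ with $s^{(0)}=1$ such that $\Tt:=\Gamma(s)^{-1}T\,\Gamma(s)=\Gamma(\tilde t)$ satisfies $\tilde t_{k1}=0$ and $\tilde t_{1k}=0$ for all $k\ge2$ on total momenta $|\bP|\le E+2$.
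\end{lemma}

\begin{proof}
Write $T=\Gamma(t^{(0)})+L$. We look for operators $d_k:\K\to\K^{\ot k}$, with $d_1=1$, such that $d=(d_k)$ satisfies $Td=d\,(Td)_1$ for $|\bP|\le E+2$. Let $\chi\in C_0^\infty(\Rl^3)$ be equal to $1$ on this ball. It suffices to solve
\begin{equation}\label{eq:dress}
d_k=\mu_k\big[(Ld)_k-d_k(Ld)_1\big],\qquad
\mu_k=\frac{\chi(\bP)}{e^{-\om(\bP)}-e^{-\sum_i\om(\bp_i)}},\qquad k\ge2 .
\end{equation}
We have $\sum_i\om(\bp_i)\ge(\bP^2+4)^{1/2}$. Hence $\mu_k$ and its derivatives with respect to any two of the momenta are bounded uniformly in $k$. Multiplication by $\mu_k$ is therefore uniformly bounded in the $*$-norm.

Use the norm $\sum_k\|d_k\|_*$. In a term of $Ld$, a path between two outer wires meets $d$ and at most two boxes of $t$. The other boxes can be estimated in operator norm, where $\sum_{k,l}\|t_{kl}\|\le e^{-1}+C|g|$. At least one box has positive order. So $d\mapsto Ld$ has norm at most $C|g|\sum_rr^3(e^{-1}+C|g|)^{r-3}=O(g)$.

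For small complex $g$, the right hand side of \eqref{eq:dress} is thus a contraction, and it has a bounded holomorphic fixed point. The recursion shows that $d_k=O(g^{k-1})$. By Cauchy's estimates, $d$ is a cluster series with boxes of type $(k,1)$ only.

On momenta in the ball, $T'=\Gamma(d)^{-1}T\Gamma(d)$ maps $\K$ into itself, so it has no boxes of type $(k,1)$ with $k\ge2$ there. Apply the same construction to $T'^*$ and take adjoints. This gives a series $e$ with boxes of type $(1,l)$ only and $e_{11}=1$, such that $\Gamma(e)T'\Gamma(e)^{-1}$ has no boxes of type $(1,l)$ with $l\ge2$ on the ball. Since $\Gamma(e)$ is the identity on $\K$, the first property is preserved. Put $\Gamma(s)=\Gamma(d)\Gamma(e)^{-1}$.
\end{proof}

By \eqref{eq:weighted}, $\Tt$ maps $\F$ to $\F_2$ and $\Gamma(s)$ maps $\F_2$ to $\F_{3/2}$. Hence
\begin{equation}\label{eq:I}
I:=\iota\,\Gamma(s)\Tt:\F\to\Hil\quad\text{is bounded, and}\quad e^{-H}I=I\Tt .
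\end{equation}
On $\F_2$ we have $I=e^{-H}\iota\Gamma(s)$. The range of $I$ contains $e^{-H}\iota\Ff$ and is therefore dense. Also, $I$ commutes with spatial translations. Let $\Phi$ be the restriction of $\iota\Gamma(s)$ to $\K$. Then
\begin{equation}\label{eq:Phi}
\|\Phi h-\phi_0(h)\Om\|\le C|g|\,\|h\|,\qquad\|\Phi h\|=(1+O(g))\|h\| .
\end{equation}

\begin{proposition}\label{prop:spectrum}
The vacuum is unique. On its orthogonal complement, the mass spectrum is contained in $\{M\}\cup[\frac32,\infty)$, where $M=1+O(g)$. The eigenspace $\Hil_1$ of mass $M$ carries the irreducible representation of spin zero. For $|\bp|\le E+2$, we have $\tilde t_{11}(\bp)=e^{-\om_M(\bp)}$ with $\om_M=(\bp^2+M^2)^{1/2}$, and $\Phi$ maps functions with such momenta into $\Hil_1$.
\end{proposition}

\begin{proof}
Restrict to total momenta $|\bP|\le E+2$. There $\Tt$ leaves $\K$ and $\bigoplus_{n\ge2}\K^{\ot n}$ invariant. On the second space its norm is at most $e^{-2}+O(g)\le e^{-3/2}$. By \eqref{eq:I}, the image of this space under $I$ has energy at least $\frac32$. On $\K$, the operator $\Tt$ multiplies by a continuous function $\la(\bp)=e^{-\om(\bp)}+O(g)$, and $e^{-H}\Phi h=\Phi\la h$.

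Since $I$ has dense range, the spectrum on $\Om^\perp$ in the region $|\bp|<\frac12$, $p^0<\frac32$ is the graph of $-\log\la$, with multiplicity one. Every Lorentz orbit of mass less than $\frac32$ in the closed forward cone meets this region, and the graph can contain only one such orbit. This proves the statements on the spectrum and on $\Hil_1$. For $|\bp|\le E+2$, the point $(-\log\la(\bp),\bp)$ lies in the spectrum and has mass $1+O(g)$. It therefore lies on the shell of mass $M$.
\end{proof}

We identify $\Hil_1$ with $L^2(d\mu)$, where $d\mu=d^3\bp/((2\pi)^32\om_M)$. Call a test function $f$ \emph{regular} if $\tilde f$ has compact support in $\{p^0>0,\ 0.9<\sqrt{p^2}<1.1\}$. Then $\phi(f)^*\Om=0$. By covariance and \eqref{eq:Phi}, $\phi(f)\Om$ is the restriction of $\tilde f$ to the mass shell, multiplied by a constant $1+O(g)$.

Define $\tilde f_t=\tilde f\,e^{i(p^0-\om_M(\bp))t}$. The vector $\phi(f_t)\Om$ does not depend on $t$, and $\|\phi(f_t)\|$ is bounded in $t$. Up to a remainder which is $O(|t|^{-\infty})$ in the Schwartz topology, $f_t$ is supported in $t$ times any given neighbourhood of $\{(1,\bp/\om_M):p\in\supp\tilde f\}$ \cite{He}. We call $f_1,\dots,f_n$ \emph{separated} if they are regular and their spatial momentum supports are pairwise disjoint.

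\begin{lemma}\label{lem:HR}
Let $f_1,\dots,f_n$ be separated, $\psi_j=\phi(f_j)\Om$, and let $c_j$ be close to $1$. The limits
\begin{equation}\label{eq:HR}
V_\pm(\psi_1\ot\cdots\ot\psi_n)=\lim_{t\to\pm\infty}\phi(f_{1,c_1t})\cdots\phi(f_{n,c_nt})\Om
\end{equation}
exist, with an error $O(|t|^{-\infty})$ which is uniform in $g$. They do not depend on the $c_j$, and they transform covariantly under $U$.
\end{lemma}

\begin{proof}
We use the swapping argument of \cite{Du}. Let $k_1,\dots,k_n$ be $t$-dependent test functions with polynomially bounded Schwartz norms. Suppose that, up to $O(|t|^{-\infty})$, they are supported in $tN_1,\dots,tN_n$, where the compact sets $N_j$ are mutually spacelike. Repeated use of Theorem \ref{thm:fields} ii) and iii) gives
\[
\phi(k_j)\phi(k_{j+1})\cdots\phi(k_n)\Om=\phi'(k_n)\cdots\phi'(k_{j+1})\phi(k_j)\Om+O(|t|^{-\infty}).
\]
Up to $O(|t|^{-\infty})$, the vector $\phi(k_1)\cdots\phi(k_n)\Om$ thus depends on $k_j$ only through $\phi(k_j)\Om$.

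Taking $k_j=\partial_tf_{j,c_jt}$ gives the convergence. Changing one $c_j$ at a time gives the independence of the $c_j$. For a Poincar\'e transformation $\la$ near the identity, the functions $\la(f_{j,t})$ and $(\la f_j)_t$ create the same vector from $\Om$, and they can be exchanged one at a time. Such transformations generate the group.
\end{proof}

We compare two kinds of asymptotic vectors, each with its list $\psi_1,\dots,\psi_n$ of one-particle states:
\begin{enumerate}
\item[a)] $\Xi_t=e^{-itH}\phi(f_{1,t})\cdots\phi(f_{n,t})\Om$ with separated $f_j$, and $\psi_j=\phi(f_j)\Om$.
\item[b)] $\Xi_t=\iota\Gamma(s)e^{-itH_0}(\eta_1\ot\cdots\ot\eta_n)$, and $\psi_j=\Phi\eta_j$. Here $H_0=\sum_j\om_M(\bp_j)$ on $\F$, and the $\eta_j$ have pairwise disjoint momentum supports in $|\bp|\le E+2$.
\end{enumerate}

\begin{lemma}\label{lem:Fock}
For any two such vectors, $\langle\Xi'_t,\Xi_t\rangle\to\delta_{n'n}\prod_j\langle\psi'_j,\psi_j\rangle$ as $t\to\pm\infty$.
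\end{lemma}

\begin{proof}
Write $h_t=e^{-it\om_M}h$. A vector of type a) is a uniform limit of linear combinations of integrals of
\[
\phi(s_1,h_{1,t})\cdots\phi(s_n,h_{n,t})\Om
\]
against $L^1$ functions of $s_1,\dots,s_n$, where the $h_j$ have disjoint compact momentum supports. This vector is a bounded holomorphic function on $0<\operatorname{Im}s_1<\dots<\operatorname{Im}s_n$. At $s_j=i\tau_j$ it is the class of the word $F_t=(\tau_1,h_{1,t})\cdots(\tau_n,h_{n,t})$.

We first take the limit at these imaginary times. Two packets $h_{i,t}$, $h_{j,t}$ with disjoint momentum supports separate in space. A box with finite $*$-norm therefore tends to zero if two such packets enter it on the same side. In particular, all cumulants of three or more letters of $F_t$ tend to zero. The cumulants of two letters contain the phase $e^{-2it\om_M}$ and tend to zero by the Riemann--Lebesgue lemma. We may thus replace $wF_t$ by $F_t$.

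By \eqref{eq:Bcirc} and Lemma \ref{lem:cluster}, the scalar product is then a matrix element of a cluster operator between two products of packets. This operator is $\Gamma(K)$, multiplied by $\Gamma(s)$ or $\Gamma(s)^*$ on each side of type b). Only the boxes of type $(1,1)$ survive in the limit. They are independent of $t$ and give the scalar products of the vectors $e^{-\tau_jH}\phi_0(h_j)\Om$ or $\Phi\eta_j$.

By Vitali's theorem, the convergence extends to all complex times in the tube. The bounded boundary values then converge in the weak-$*$ sense, and integration over the $s_j$ gives the claim.
\end{proof}

Products of separated states are total in $\Hil_1^{\ot n}$. Lemmas \ref{lem:HR} and \ref{lem:Fock} therefore prove the following result.

\begin{theorem}\label{thm:wave}
The maps $V_\pm$ extend to isometries from the full Fock space over $\Hil_1$ into $\Hil$. They intertwine the free representation of the Poincar\'e group with $U$. In particular, the S-matrix $S=V_+^*V_-$ is Poincar\'e invariant.
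\end{theorem}

For $\eta=\eta_1\ot\cdots\ot\eta_n$ as in b), Lemma \ref{lem:Fock} gives the limit of $\|\Xi_t\|$ and the limits of the scalar products of $e^{itH}\Xi_t$ with a total set in $\Ran V_\pm$. Together they imply
\begin{equation}\label{eq:ident}
\lim_{t\to\pm\infty}e^{itH}Ie^{-itH_0}\eta=e^{-H}V_\pm(\Phi\eta_1\ot\cdots\ot\Phi\eta_n)\in\Ran V_\pm .
\end{equation}

\section{Asymptotic completeness}\label{sec:AC}

After the dressing of Lemma \ref{lem:dress}, the transfer operator differs from $T_0=e^{-H_0}$ only where two neighbouring letters are close to each other, or where the energy is high. This allows us to adapt the weak coupling method of Kato \cite{Ka} and of Iorio and O'Carroll \cite{IO}.

For $j\ge1$, let $Y_j$ be multiplication by $\jp{\bx_j-\bx_{j+1}}^{-2}$ on words of length greater than $j$, and zero on shorter words. Let $Y_0$ be the projection onto $H_0\ge E+2$. Put $Y=(2^{-j/4}Y_j)_{j\ge0}:\F\to\bigoplus_j\F$.

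\begin{lemma}\label{lem:LAP}
\begin{enumerate}
\item[i)] $\Tt=T_0+Y^*ZY$ with $\|Z\|\le C|g|$.
\item[ii)] $\|Y(T_0-z)^{-1}Y^*\|\le C$ for $e^{-E-1/2}\le\operatorname{Re}z\le2$ and $0<|\operatorname{Im}z|\le c$, uniformly in $g$.
\end{enumerate}
\end{lemma}

\begin{proof}
i) Let $\delta=\tilde t-e^{-\om_M}$, where the subtraction affects only the box of type $(1,1)$. Ordering the terms according to the first factor $\delta$ gives
\[
\Tt-T_0=\sum_{j\ge1}\sum_{k,l}(e^{-\om_M})^{\ot(j-1)}\ot\delta_{kl}\ot\Tt .
\]
If $k=1$ or $l=1$, then $\delta_{kl}$ vanishes on total momenta $|\bP|\le E+2$, by Lemma \ref{lem:dress} and Proposition \ref{prop:spectrum}. The corresponding terms are unchanged by multiplication with $Y_0$ on both sides, and their sum has norm $O(g)$.

If $k,l\ge2$, put $y=\jp{\bx_1-\bx_2}^{2}$. The norms of $y^2\delta_{kl}$ and $\delta_{kl}y^2$ are at most $C\|\delta_{kl}\|_*$. By the three lines theorem, so is the norm of $y\delta_{kl}y$. For fixed $j$, these terms therefore add up to $Y_jZ_jY_j$ with $\|Z_j\|\le C|g|e^{-Mj}$. Since $\sqrt2\,e^{-M}<1$, the claim follows.

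ii) Put $\zeta=-\log z$. Choose $\chi\in C_0^\infty(\Rl^3)$ equal to $1$ for $|\bp|\le E+1$. Let $\Lambda$ be $\chi^{\ot n}$ on words of length $n\le2E+2$, and zero on longer words. Then $\Lambda=1$ where $H_0\le E+1$. Extracting the pole of $(e^{-\la}-z)^{-1}$ at $\la=\zeta$, we get
\[
(T_0-z)^{-1}=-z^{-1}\Lambda(H_0-\zeta)^{-1}+O(1).
\]
The operator $Y_0(T_0-z)^{-1}$ is bounded. It remains to bound, for finitely many $j,k\ge1$, the integrals
\[
\int_0^\infty e^{\pm it\zeta}\,Y_j\Lambda e^{\mp itH_0}Y_k\,dt,\qquad\pm\operatorname{Im}\zeta>0 .
\]

Let $j=k$. At fixed total momentum $\bP$ of the pair, the function $\om_M(\bq)+\om_M(\bP-\bq)$ has a Hessian which is uniformly positive on the support of the cutoffs. By stationary phase, the kernel of the evolution in the relative position is bounded by $C\jp t^{-3/2}$. As $\jp\bx^{-2}\in L^2(\Rl^3)$, the integrand has norm at most $C\jp t^{-3/2}$.

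Let $|j-k|=1$. The two pairs share one letter. The evolution of every other letter commutes with $Y_j$ or with $Y_k$ and can be moved outside. What remains is a direct integral of operators $\jp{\bx-\ba}^{-2}\chi e^{\mp it\om_M}\jp{\bx-\ba'}^{-2}$, whose norm is again at most $C\jp t^{-3/2}$.

Let $|j-k|\ge2$. Apart from a contraction acting on the other letters, the integrand is $Q_k(t)^*Q_j(t)$. Here $Q_j(t)$ is $Y_j$ times the cut off evolution of the pair $(j,j+1)$, and $Q_k(t)$ is the analogous operator for the pair $(k,k+1)$ with the time reversed. We have used that operators on disjoint pairs commute. The estimate for $j=k$, with $\chi^2$ in place of $\chi$, implies $\int\|Q_j(t)\xi\|^2dt\le C\|\xi\|^2$, and likewise for $Q_k$. The Schwarz inequality finishes the proof.
\end{proof}

Put $A=e^{-H}$. Call $\eta\in\F$ a \emph{low packet} if it is $\Om$, or a tensor product of functions which are smooth in momentum space, have disjoint compact supports, and satisfy $H_0<E+1$ on the support of the product. Low packets are total in the spectral subspace $H_0<E+1$.

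\begin{lemma}\label{lem:Cook}
For a low packet $\eta$, the limits $\lim_{r\to\pm\infty}e^{irA}Ie^{-irT_0}\eta$ exist and lie in $\Ran V_\mp$.
\end{lemma}

\begin{proof}
We treat $r\to+\infty$. Let $r\ge0\ge t$. The derivative of $rT_0+tH_0$ with respect to the relative momentum of the letters $j$ and $j+1$ is $t-re^{-H_0}$ times the difference of their velocities. On the support of $\eta$, its modulus is at least $c(r+|t|)$. Since also $Y_0\eta=0$, non-stationary phase gives
\[
\|Ye^{-i(rT_0+tH_0)}\eta\|\le C(1+r+|t|)^{-2}.
\]
By \eqref{eq:I} and Lemma \ref{lem:LAP} i), $AI-IT_0=IY^*ZY$. Cook's argument shows that the limit $J\eta$ exists and that $\|(J-I)e^{-itH_0}\eta\|\le C(1+|t|)^{-1}$.

The bounded operator $J$ intertwines $T_0$ with $A$, and hence $H_0$ with $H$. Therefore $J\eta=\lim_{t\to-\infty}e^{itH}Ie^{-itH_0}\eta$, and \eqref{eq:ident} applies.
\end{proof}

\begin{theorem}\label{thm:AC}
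For every $E$ there is $g(E)>0$ such that, for $|g|\le g(E)$, both $\Ran V_+$ and $\Ran V_-$ contain all states of mass less than $E$. In particular, $S$ is unitary on the scattering states of total mass less than $E$.
\end{theorem}

\begin{proof}
The range of $V_-$ is closed and Poincar\'e invariant. It is therefore enough to show that a vector $\Psi\perp\Ran V_-$ with energy at most $E$ vanishes. The argument for $V_+$ is the same with the direction of $r$ reversed.

Put $u(r)=I^*e^{-irA}\Psi$. This function is bounded, its frequencies lie in $[e^{-E},1]$, and
\begin{equation}\label{eq:u}
iu'(r)=T_0u(r)+Y^*f(r),\qquad f(r)=Z^*Yu(r).
\end{equation}
As $I$ has dense range, it suffices to prove $u=0$.

We first show that $Yu\in L^2(\Rl)$. For $z=\la\pm i\eps$, the vector $\rho(z)=I^*(A-z)^{-1}\Psi$ satisfies
\[
Y\rho(z)=Y(T_0-z)^{-1}u(0)-Y(T_0-z)^{-1}Y^*Z^*\,Y\rho(z).
\]
Let $\la\in\Delta=[e^{-E-1/4},\frac32]$. For small $g$, Lemma \ref{lem:LAP} gives $\|Y\rho(z)\|\le2\|Y(T_0-z)^{-1}u(0)\|$.

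Let $Q$ be the spectral projection of $T_0$ for $[e^{-E-1/2},2]$. By Kato's criterion \cite[Thms.~XIII.25, XIII.30]{RS}, Lemma \ref{lem:LAP} ii) implies that $\int\|YQ(T_0-z)^{-1}\xi\|^2d\la\le C\|\xi\|^2$, uniformly in $\eps$. The operator $(1-Q)(T_0-z)^{-1}$ is bounded for $\la\in\Delta$. Outside $\Delta$ we have $\|\rho(z)\|\le C\jp\la^{-1}$. Hence $Y\rho(\la\pm i\eps)$ is bounded in $L^2(d\la)$ as $\eps\to0$. Plancherel's theorem gives $Yu\in L^2$, and thus $f\in L^2$.

Next, \eqref{eq:u} and an integration by parts yield, for $\eps>0$,
\begin{equation}\label{eq:Abel}
u(r)=\eps\int_0^\infty e^{-\eps r'}e^{ir'T_0}u(r+r')\,dr'+i\int_0^\infty e^{-\eps r'}e^{ir'T_0}Y^*f(r+r')\,dr' .
\end{equation}
The first term is bounded, and we claim that it tends weakly to zero as $\eps\to0$. Its scalar product with $\eta$ is an Abel mean of the function $r'\mapsto\langle e^{-ir'T_0}\eta,u(r+r')\rangle$. If $\eta$ is a low packet, this function tends to zero by Lemma \ref{lem:Cook}, because $\Psi\perp\Ran V_-$. If $\eta$ has $H_0\ge E+\frac12$, the function is bounded and its frequencies avoid a neighbourhood of zero, so its Abel mean tends to zero. These two kinds of vectors are total, which proves the claim.

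Now apply $Y$ to the second term of \eqref{eq:Abel}. It acts on $f$ by the Fourier multiplier $-Y(T_0-\la+i\eps)^{-1}Y^*$, and only $\la\in[e^{-E},1]$ occurs. By Lemma \ref{lem:LAP} and Fatou's lemma,
\[
\|Yu\|_{L^2}\le C\|f\|_{L^2}\le C|g|\,\|Yu\|_{L^2}.
\]
For small $g$, this forces $Yu=0$ and $f=0$. The second term in \eqref{eq:Abel} then vanishes, and letting $\eps\to0$ gives $u=0$.
\end{proof}

\section{Momentum transfer and particle production}\label{sec:amplitudes}

We now show that the leading terms of the S-matrix are given by planar trees. The corresponding result for $P(\phi)_2$ models is due to \cite{EEF}. In our case the necessary regularity in $g$ follows from separate analyticity.

Let $\kappa^{\rm W}$ be the free cumulant of the Wightman functions of $\phi$. Let $\kappa^{\rm tree}$ be the continuation to real times of the sum of all planar trees, taken from the sector of increasing Euclidean times.

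\begin{lemma}\label{lem:smooth}
For $n\ge2$ there is a Schwartz norm $\|\cdot\|'$ such that, for $|g|\le g_0/2$,
\[
\big|\kappa^{\rm W}(f_1,\dots,f_{n+2})-g^n\kappa^{\rm tree}(f_1,\dots,f_{n+2})\big|\le|g|^{n+1}\prod_j\|f_j\|' .
\]
\end{lemma}

\begin{proof}
Let $k(g,z)$ be the cumulant of the functions \eqref{eq:schwinger}, for unit vectors $h_j$ and time differences $z_1,\dots,z_{n+1}$. For real $g$, it is holomorphic and uniformly bounded on $\operatorname{Re}z_j>0$. For $z_j>0$, it is holomorphic and uniformly bounded on $|g|<g_0$. Substitute $g=g_0\tanh(\pi y_0/4)$ and $z_j=e^{\pi y_j/2}$, so that all variables range over the strip $|\operatorname{Im}y|<1$.

The cross theorem \cite{JP} states that such a separately holomorphic function extends holomorphically, with the same bound, to the domain $|\operatorname{Im}y_0|+\max_{j\ge1}|\operatorname{Im}y_j|<1$. Cauchy's estimate at real $|g|\le g_0/2$ now gives
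\[
|\partial_g^{n+1}k(g,z)|\le C\max_j\big(|z_j|/\operatorname{Re}z_j\big)^{n+1}.
\]
The Taylor series of $k$ in $g$ starts with $g^n$ times the sum of the trees. Hence the Taylor remainder, divided by $g^{n+1}$, is holomorphic in the tube and obeys this bound. Its boundary values form a bounded set of tempered distributions \cite[Thm.~IX.16]{RS}.
\end{proof}

Consider incoming momenta $q_1,q_2$ and outgoing momenta $p_1,\dots,p_n$. Put
\[
(k_1,\dots,k_{n+2})=(-p_n,\dots,-p_1,q_1,q_2),\qquad x_j=\frac1{1-(k_j+k_{j+1})^2},
\]
with cyclic indices. The planar trees with four and five legs give $\mathcal T_2=x_1+x_2$ and $\mathcal T_3=\sum_{j=1}^5x_jx_{j+2}$.

\begin{theorem}\label{thm:ampl}
Let $n\in\{2,3\}$, and let $f_1,\dots,f_n$ and $f'_1,f'_2$ be two separated families. Put $\psi_j=\phi(f_j)\Om$ and $\psi'_j=\phi(f'_j)\Om$. As $g\to0$,
\begin{multline*}
\langle\psi_1\ot\cdots\ot\psi_n,(S-1)(\psi'_1\ot\psi'_2)\rangle\\
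=ig^n\int(2\pi)^4\delta\Big(\sum_jp_j-q_1-q_2\Big)\,\mathcal T_n\prod_{j=1}^n\overline{\tilde f_j(p_j)}\,d\mu(p_j)\prod_{j=1}^2\tilde f'_j(q_j)\,d\mu(q_j)+o(g^n),
\end{multline*}
where the integral is taken at mass $1$. For all small $g\ne0$, the theory has non-zero elastic amplitudes with momentum transfer and non-zero $2\to3$ amplitudes.
\end{theorem}

\begin{proof}
Approximate both scattering states as in \eqref{eq:HR}, at times $t$ and $-t$. Choose the constants $c_j$ so that the operators in the resulting Wightman function are centred at strictly decreasing times. The error is $O(t^{-\infty})$, uniformly in $g$.

Expand this Wightman function into free cumulants. All three-point functions vanish, since two regular test functions create states of mass at least $1.8$, while one creates a state of mass $M$. The products of two-point functions give exactly the matrix element of $1$. What remains is $\kappa^{\rm W}$.

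We apply Lemma \ref{lem:smooth} and replace $M$ by $1$ in the test functions. Together these steps cost $O(|g|^{n+1}t^N)$ for some $N$. Taking $t=|g|^{-1/2N}$, we are left with computing the limit of $\kappa^{\rm tree}$ on these test functions as $t\to\infty$.

For a tree with fixed spatial momenta, put
\[
k(\tau;w)=\int\prod_vds_v\prod_ee^{-w_e|s_e-s'_e|},
\]
where $s_e,s_e'$ are the times at the ends of $e$, and the end points have the times $\tau_j$. The Euclidean function is $k(\tau;\om)/\prod_e2\om_e$. Split the integral according to the order of all times. Each gap before the first or after the last $\tau_j$ gives a factor $1/\sum w_e$, with a non-empty sum. The other integrals run over bounded simplices.

It follows that $k$ extends continuously to $\operatorname{Re}w_e\ge0$, $\operatorname{Im}w_e\ge0$, $|w_e|\ge1$, with a polynomial bound in $\tau$. It also follows that, on each sector of ordered times, $k(\cdot\,;\om)$ is an entire function which is polynomially bounded at imaginary arguments. We continue the scaling relation $k(\zeta\tau;w)=\zeta^nk(\tau;\zeta w)$ to $\zeta=i$. This shows that at decreasing real times $\kappa^{\rm tree}$ is the sum over trees of $i^nk(\cdot\,;i\om)/\prod_e2\om_e$. Our test functions are $O(t^{-\infty})$ outside this sector, so we may use this expression at all times.

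Taking $w_e=i\om_e+\eps$ with $\eps\downarrow0$, we obtain the Feynman rules: a factor $i$ for each vertex and $i/(p^2-1+i0)$ for each edge. On the supports of regular test functions, each $(k_j+k_{j+1})^2$ is at least $1.8^2$ or at most $0.2^2$. The inner edges are therefore non-singular, and together with the vertices they give $i\mathcal T_n$.

For each leg, let $u_j$ be its energy minus $\om$. The leg contributes $ie^{-iu_jc_jt}/(u_j+i0)$, divided by its energy plus $\om$. Since the incoming velocities differ, the integration over the spatial momenta removes the delta function and leaves a smooth, compactly supported function of the $u_j$. As $t\to\infty$, the distribution $ie^{-iu_jc_jt}/(u_j+i0)$ tends to $2\pi\delta(u_j)$. This proves the formula.

In terms of the Mandelstam variables, $\mathcal T_2=(u-2)/((1-s)(1-t))$. This is strictly positive in the physical region, at every scattering angle. For $n=3$, take
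\begin{equation}\label{eq:config}
q_{1,2}=(\tfrac52,0,\mp\tfrac12\sqrt{21},0),\qquad p_{1,3}=(2,\pm\sqrt3,0,0),\qquad p_2=(1,0,0,0).
\end{equation}
Then $(x_1,\dots,x_5)=(-\frac15,-\frac15,\frac19,-\frac1{24},\frac19)$ and $\mathcal T_3=-\frac5{324}$. Non-negative wave functions concentrated near these configurations make the integrals non-zero.
\end{proof}

\section{A wedge-local net}\label{sec:net}

Let $\M$ be the von Neumann algebra generated by the $\phi(f)$ with $\supp f\subset W_0$. A rotation taking $W_0$ to $W_0'$ maps $\M$ to the algebra of $\phi$ in $W_0'$, whereas it is the algebra of $\phi'$ that commutes with $\M$. Thus wedge-locality holds up to the twist $\Theta$. The twist can be removed by changing the representation on multi-particle states. Since we do not know the spectrum above the mass $E$, we also add a decoupled free theory in that range.

\begin{proposition}\label{prop:net}
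Let $E>5$ and let $g\neq0$ be small. There are a generalized free theory with masses at least $E$, Hilbert space $\Hil_{\rm f}$ and wedge algebra $\mathcal N$, and a representation $\hat U$ of the proper orthochronous Poincar\'e group on $\Hil\ot\Hil_{\rm f}$, such that
\[
\la W_0\mapsto\hat U(\la)(\M\ot\mathcal N)\hat U(\la)^*
\]
is an isotonous, covariant and wedge-local net with cyclic vacuum. The representation $\hat U$ agrees with the product representation on the translations, on the stabilizer of $W_0$, and on $\Hil_1$. For every wedge, the scattering amplitudes of the net in the sense of \cite{BBS,Du} are matrix elements of $S$. They include non-zero production amplitudes.
\end{proposition}

\begin{proof}
Let $\mathcal G$ be the group of all $(a,\La)$ with $\La W_0=\pm W_0$, and let $\epsilon$ be the character of $\mathcal G$ given by this sign. The orbits of $\mathcal G$ in the open forward cone are labelled by the mass and by the modulus of the transverse momentum $(p^2,p^3)$. If the latter is non-zero, the stabilizer in the Lorentz part of $\mathcal G$ has order two. It is generated by a rotation by $\pi$, on which $\epsilon=-1$.

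By Mackey's theory, the restriction to $\mathcal G$ of a representation with positive masses is determined by its mass measure class and by the multiplicities of the two characters of this stabilizer. Multiplication by $\epsilon$ exchanges the two characters. Every integer spin greater than zero contains both.

Let $\Hil^-=\ker(\Theta+1)$. It is orthogonal to $\Om$ and $\Hil_1$. By Theorem \ref{thm:AC}, its part of mass less than $E$ has absolutely continuous mass spectrum in $[2M,E)$. The swapping relation in the proof of Lemma \ref{lem:HR} shows that $\Theta$ exchanges the particles in a two-particle state. So this part contains all odd spins at almost every such mass. Both multiplicities are infinite, and on $\mathcal G$ it is equivalent to its product with $\epsilon$.

Let $\nu$ be the sum of Lebesgue measure on $[E,\infty)$ and a mass spectral measure of the remaining part of $\Hil^-$. Let $\K_{\rm f}$ carry infinitely many copies of all integer spins over $\nu$, and let $\Hil_{\rm f},\mathcal N$ be its Bose second quantization \cite{BGL}. A tensor product of massive representations has absolutely continuous mass spectrum. Hence the part of $\Hil^-\ot\Hil_{\rm f}$ with mass at least $E$ has a mass measure which is absolutely continuous with respect to $\nu$. With or without the factor $\epsilon$, its direct sum with $\Om\ot\K_{\rm f}$ is equivalent on $\mathcal G$ to $\K_{\rm f}$.

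Let $U_0$ be the product representation. We have found a unitary $X$, equal to $1$ on the vacuum and on $\Hil_1$, such that $\hat U=XU_0X^*$ satisfies
\[
\hat U(\la)=U_0(\la)\,(\Theta\ot1)^{(1-\epsilon(\la))/2},\qquad\la\in\mathcal G .
\]
If $\la W_0\subset W_0$ or $\la W_0\subset W_0'$, then $\la\in\mathcal G$. By Theorem \ref{thm:fields}, $\hat U(\la)$ maps $\M\ot\mathcal N$ into itself in the first case, and into its commutant in the second. These are the conditions under which the stated formula defines a wedge-local net \cite{BLS}.

The fields $\phi$ and $\phi'$, smeared in compact regions, belong to translates of the algebras of $W_0$ and $W_0'$, respectively. The scattering states for $W_0$ are therefore the vectors \eqref{eq:HR} whose velocities in the $x^1$-direction decrease from left to right (outgoing) or increase (incoming). The amplitudes for other wedges follow by covariance, and they are again matrix elements of $S$ because $S$ is invariant. After a rotation taking the direction $(1,1,0)$ to the $x^1$-axis, the configuration \eqref{eq:config} has the required order.
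\end{proof}

\section{Conclusions}\label{sec:concl}

Deforming the vacuum functional of the free field on the full Fock space leads to a four-dimensional theory whose S-matrix is Lorentz invariant, changes the particle number, and is unitary across any prescribed number of production thresholds. Its fields create multi-particle components from the vacuum, so the obstruction for temperate polarization-free generators does not arise. Planarity was used in two ways. It makes the perturbation series converge, and it arranges the particles along a chain, which underlies the positivity argument and the calculus of cluster operators.

Several questions remain. Our bound $g(E)$ deteriorates as $E$ grows, because the dressing and the dispersive estimates are not uniform under boosts. Completeness at all masses for a fixed coupling would require covariant versions of both. It would also make the auxiliary free theory in Proposition \ref{prop:net} unnecessary.

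The particles obey infinite statistics, and the amplitudes depend on the order of their arguments. In the net of Section \ref{sec:net}, each wedge selects one order, so the states ordered with respect to a single wedge do not exhaust the scattering states. We do not expect this net to contain non-trivial compactly localized observables. A model with the same scattering properties and Bose statistics would have to include the non-planar diagrams, for which the present convergence argument is not available.

\end{document}
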